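# Blow up rates near the ground state for the radial cubic NLS in 2D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial solutions of the mass critical NLS in the plane which blow up in finite time and have mass close to that of the ground state. For $H^2$ data we prove that only two blow up rates are possible, the log-log rate and the pseudo-conformal rate $(T-t)^{-1}$. For $H^1$ data we prove that any other rate is strictly faster than $(T-t)^{-3/2}$.

## §1 Introduction

We study radial solutions of the mass critical NLS
$$iu_t+\Delta u+|u|^2u=0,\qquad (t,x)\in[0,T)\times\mathbb R^2,\qquad u(0)=u_0\in H^1. \tag{1.1}$$
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. Solutions with $\|u_0\|_2<\|Q\|_2$ are global. Just above this mass there are two classical laws of blow up, the log-log law and the pseudo-conformal law:
$$\lim_{t\to T}\frac{\|\nabla u(t)\|_2}{\|\nabla Q\|_2}\Big(\frac{T-t}{\log|\log(T-t)|}\Big)^{1/2}=\frac1{\sqrt{2\pi}}, \tag{1.2}$$
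$$\lim_{t\to T}\,(T-t)\|\nabla u(t)\|_2\in(0,\infty). \tag{1.3}$$
We say that a blow up solution *has a rate* if $\|\nabla u(t)\|_2$ is bounded above and below by positive multiples of a nondecreasing function. Equivalently, the function
$$\Omega(t)=\sup_{t\le t'<T}\frac{\|\nabla u(t)\|_2}{\|\nabla u(t')\|_2}$$
is bounded. Our result is the following.

**Theorem 1.1.** *There is $\alpha^*>0$ with the following property. Let $u_0\in H^1(\mathbb R^2)$ be radial with $\|u_0\|_2<\|Q\|_2+\alpha^*$, and suppose that $u$ blows up at a time $T<\infty$.*

1. *If $u_0\in H^2$, then either (1.2) holds, or (1.3) holds, or $\int_0^T\Omega(t)^3dt=\infty$. In particular, if $u$ has a rate then it satisfies (1.2) or (1.3).*
2. *If $u_0$ is only in $H^1$ and $u$ has a rate, then either (1.2) holds, or (1.3) holds, or*
$$\lim_{t\to T}(T-t)^{3/2}\|\nabla u(t)\|_2=\infty .$$

**Corollary 1.2.** *Let $u_0\in H^1$ be radial with $xu_0\in L^2$ and $\|u_0\|_2<\|Q\|_2+\alpha^*$. Suppose that $T=\infty$, that $\|\nabla u(t)\|_2\to\infty$ and that $u$ has a rate. Then $t^{-1/2}\|\nabla u(t)\|_2\to\infty$. There is no such solution with $u_0\in H^2$ and $|x|^2u_0\in L^2$.*

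*Remark.* Both (1.2) and (1.3) occur for radial Schwartz data, so the list of rates in claim 1 is exact. We do not decide whether the last alternative of claim 1, in which $\|\nabla u(t)\|_2$ has unbounded oscillations, can occur. Nor do we prove that the exponent $3/2$ is optimal.

*Remark.* As in the Merle–Raphaël theory in 2D, we use the Spectral Property, Theorem 2.1 (2) below. Its published proof [FMR] is numerically assisted. We make no other spectral hypothesis.

The law (1.2) is due to Perelman [P] in 1D and to Merle & Raphaël [MR1–MR4]. The law (1.3) holds at minimal mass by Merle [M]. It also holds for the solutions of Bourgain & Wang [BW]; see further [KS, MRS]. The result closest to ours is by Raphaël [R]. Together with [MR4], it shows that near the ground state either (1.2) holds or $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. It gives no upper bound and no further restriction in the second case. The recent universal bound of Kwak & Kwon [KK] concerns the log-log end of the scale.

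Whether one bubble can blow up faster than $(T-t)^{-1}$ is described as a long-standing problem by Martel & Raphaël [MaR]; see also [MP]. With several bubbles, [MaR] obtains the rate $|\log(T-t)|/(T-t)$, and the rate $\log t$ in infinite time. Theorem 1.1 shows that, near the ground state, radial $H^2$ solutions have no faster rate at all, and that radial $H^1$ solutions obey a second gap. For the critical gKdV equation the rate is rigid for decaying data [MMR1] and is not rigid in $H^1$ [MMR2]. In Theorem 1.1 regularity takes the place of decay.

The main tool comes from Cuccagna's construction [C] of an invariant set for the supercritical NLS in 1D, and goes back to Buslaev & Perelman [BP]. Let $P_\pm$ be the projections on the two halves of the continuous spectrum of the linearization. Then $P_+-P_-$ commutes with the linearized flow and differs from the generator $\sigma_3$ of phase rotations only by a localized operator. In [C] this makes it possible to work in the energy space, where the modulation parameters converge with no rate.

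Here we use the same fact to correct the excess mass of the soliton by a localized quadratic form. The corrected quantity $A$ has a cubic derivative, and the scale $\lambda$ of the soliton obeys approximately
$$c_0\lambda^3\lambda_{tt}=-A-\mathcal F,$$
with $\mathcal F$ quadratic in the radiation. Without $\mathcal F$ this is the formal adiabatic law, see [FP]. We show that the radiation near the soliton sits essentially at the edges of the continuous spectrum. There $\mathcal F$ is positive on average, and the cubic terms in the derivative of $A$ are nonresonant. So $\lambda$ is almost concave, which leads to (1.3).

All functions of the space variable are radial. We set $(g,h)=\operatorname{Re}\int g\bar h$, $\langle y\rangle=(1+|y|^2)^{1/2}$, $r=|y|$, $\Lambda=1+y\cdot\nabla$ and $f(u)=|u|^2u$. The energy is $E=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$. We write
$$\|g\|_{H^q_\beta}=\|e^{\beta\langle y\rangle}g\|_{H^q},\qquad \kappa=\tfrac1{10},\qquad [g]_q=\|g\|_{H^q_{-\kappa}},\qquad D(g)=\int|\nabla g|^2+\int|g|^2e^{-|y|}.$$
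We will use $H^{1/2}\subset L^4$ and the Hardy inequality $\|\langle y\rangle^{-2}g\|_2^2\lesssim D(g)$.

## §2 Linearization, spectral projections and modulation

We have $f(Q+w)=Q^3+Vw+N(w)$, where
$$Vw=Q^2(2w+\bar w),\qquad N=N_2+f,\qquad N_2(w)=Q(2|w|^2+w^2).$$
Set $\mathcal L=-\Delta+1-V$ and $c_0=\|yQ\|_2^2/4$. There is a real function $\rho$, with $|\rho|\lesssim\langle y\rangle^3Q$, such that
$$\mathcal L(iQ)=0,\quad \mathcal L\Lambda Q=-2Q,\quad \mathcal L(i|y|^2Q)=-4i\Lambda Q,\quad \mathcal L\rho=\tfrac14|y|^2Q. \tag{2.1}$$
Moreover $(Q,\Lambda Q)=0$, $(\Lambda Q,|y|^2Q)=-4c_0$ and $(\rho,Q)=c_0/2$.

Let $\sigma_1,\sigma_3$ be the Pauli matrices. For $\vec w={}^t(w,\bar w)$ the equation $iw_s=\mathcal Lw$ becomes $i\vec w_s=H\vec w$, with
$$H=H_0+\mathcal V,\qquad H_0=\sigma_3(-\Delta+1),\qquad \mathcal V=-Q^2\sigma_3(2+\sigma_1).$$
An operator commuting with $\psi\mapsto\sigma_1\bar\psi$ is identified with the real linear operator it induces on $w$.

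Let $N_g$ be the span of $iQ,\Lambda Q,i|y|^2Q,\rho$, on which $H$ is nilpotent. It has the invariant complement
$$(w,Q)=(w,|y|^2Q)=(w,i\Lambda Q)=(w,i\rho)=0. \tag{2.2}$$
We denote by $P_d$ and $P_c$ the projections on $N_g$ and on this complement. The following facts are known.

**Theorem 2.1.**

1. *If $w\in H^1$ satisfies (2.2), then $(\mathcal Lw,w)\gtrsim\|w\|_{H^1}^2$.*
2. *For $w=w_1+iw_2\in H^1$ set $\mathcal H(w)=\|\nabla w\|_2^2+\int Q\,(y\cdot\nabla Q)(3w_1^2+w_2^2)$. Then*
$$\mathcal H(w)\ge cD(w)-C\{(w,Q)^2+(w,\Lambda Q)^2+(w,i\Lambda Q)^2+(w,i\Lambda^2Q)^2\}.$$
3. *Let $u$ be as in Theorem 1.1, with $\alpha^*$ small. Then either (1.2) holds or $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. For $t$ near $T$,*
$$u(t,x)=\tilde\lambda^{-1}e^{i\tilde\gamma}(Q_{\tilde b}+\tilde v)(x/\tilde\lambda),$$
*with $C^1$ parameters and profiles satisfying $\|Q_b-Q\|_{H^1}\lesssim|b|$. The quantity $|\tilde b|+\|\tilde v\|_{H^1}$ is uniformly small as $\alpha^*\to0$. With $d\tilde s=dt/\tilde\lambda^2$ and $\mathcal E=\tilde\lambda^2|E|+e^{-c/|\tilde b|}$,*
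$$\Big|\frac{\tilde\lambda_{\tilde s}}{\tilde\lambda}+\tilde b\Big|\le C(D(\tilde v)+\mathcal E),\qquad \tilde b_{\tilde s}\ge cD(\tilde v)-C\mathcal E. \tag{2.3}$$

Claim 1 is in [W], claim 2 in [FMR], and claim 3 in [MR1, MR2, R, MR4].

**Lemma 2.2.** *$H$ has no nonzero real eigenvalue. The solutions of $H\psi=\psi$ in $H^1_{-\kappa}$ are the multiples of a real vector $\psi_0={}^t(\xi_0,\zeta_0)$, for which $r\xi_0'-1$ and $\zeta_0$ decay exponentially. Furthermore*
$$\inf_{\alpha\in\mathbb C}[\psi-\alpha\psi_0]_1\lesssim[(H-1)\psi]_{-1}. \tag{2.4}$$

*Proof.* Let $H\psi=\omega\psi$ with $\psi={}^t(\xi,\zeta)$. By symmetry we can take $\omega>0$. Variation of constants in the two radial equations gives the following. If $\psi\in L^2$, then $\psi$ decays exponentially. If $\omega=1$ and $\psi\in H^1_{-\kappa}$, then $\zeta$ and $\xi-c\log r-c'$ decay exponentially for some $c,c'$. The same holds for the derivatives.

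We claim that $\psi=0$ in the first case, and also in the second case if $c=0$. The function $w=e^{-i\omega s}\xi+e^{i\omega s}\bar\zeta$ solves $iw_s=\mathcal Lw$ and is periodic with mean zero. By (2.1), $(w,Q)$ is constant, hence zero. Then $(w,i\Lambda Q)$ vanishes for the same reason.

Choose real periodic $c_1(s),c_2(s)$ so that $\tilde w=w+c_1\Lambda Q+ic_2Q$ is also orthogonal to $\Lambda Q$ and $i\Lambda^2Q$. Then
$$i\tilde w_s-\tilde w=-\Delta\tilde w-V\tilde w+i\dot c_1\Lambda Q+(2c_1-\dot c_2)Q.$$
Both this function and $\nabla\tilde w$ decay exponentially. Hence
$$\tfrac12\tfrac d{ds}(i\tilde w,y\cdot\nabla\tilde w)=(i\tilde w_s-\tilde w,\Lambda\tilde w)=\mathcal H(\tilde w)\gtrsim D(\tilde w).$$
Theorem 2.1 (2) applies here because logarithmic cutoffs approximate $\tilde w$ in the norm $D^{1/2}$. Integrating over a period gives $\tilde w=0$. So $\psi$ lies in the generalized kernel, and $\psi=0$ since $\omega\ne0$.

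Now consider operators $H^1_{-\kappa}\to H^{-1}_{-\kappa}$. Two integrations in $r$ from the origin show that $-\Delta$ is onto, and its kernel consists of the constants. The operator $\Delta-2$ is invertible and $\mathcal V$ is compact. So $H-1$ is Fredholm of index one. The map $\psi\mapsto c$ is injective on its kernel, which is therefore a line. The estimate (2.4) follows. ∎

By Theorem 2.1 (1), $H$ is selfadjoint on $P_cH^1$ for the scalar product $\langle\sigma_3H\cdot,\cdot\rangle_{L^2}$. By Lemma 2.2 and Weyl's theorem, its spectrum there lies in $\{|\omega|\ge1\}$. Let $P_\pm$ be the spectral projections on $\pm[1,\infty)$, extended by zero on $N_g$. Set
$$\Pi=P_+-P_-,\qquad K=\sigma_3\Pi-1.$$
The first claim of the next lemma is the version we need of the estimate used in [BP, C].

**Lemma 2.3.** *$K$ is symmetric and bounded from $H^q_{-1/2}$ to $H^q_{1/2}$ for $|q|\le1$. We have $K=-1$ on $N_g$, and*
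$$(Kw,i\mathcal Lw)=(w,iVw)\qquad\text{for }w\in H^1_{-\kappa}. \tag{2.5}$$

*Proof.* Write $R(z)=(H-z)^{-1}$ and $R_0(z)=(H_0-z)^{-1}$. By the spectral theorem,
$$\Pi=\frac1{2\pi}\sum_\pm\mathrm{p.v.}\int_{\mathbb R}R(\pm\tfrac12+i\eta)\,d\eta,$$
where the contributions of $N_g$ cancel. The same formula with $R_0$ gives $\sigma_3$.

On these two lines $R$ is uniformly bounded on $H^q$. The kernel of $R_0$, multiplied by $e^{|y|/2}$, has $L^1$ norm $O(\langle\eta\rangle^{-1})$. Hence
$$R-R_0=-R_0(\mathcal V-\mathcal VR\mathcal V)R_0$$
has norm $O(\langle\eta\rangle^{-2})$ from $H^q_{-1/2}$ to $H^q_{1/2}$. This proves the bound on $K$.

Symmetry follows from $H^*=\sigma_3H\sigma_3$, and $K=-1$ on $N_g$ by definition. Since $\Pi$ commutes with $H$, the form $((1+K)w,w)$ is conserved by $iw_s=\mathcal Lw$. Differentiating it gives (2.5) for Schwartz $w$, and the general case follows by density. ∎

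By density, $\Pi H=H\Pi$ and $\Pi^2=P_c$ also hold on $H^1_{-\kappa}$. We define two quadratic forms,
$$\mathfrak q(w)=\|\nabla w\|_2^2-(Vw,w)-(Kw,w),\qquad \mathcal F(w)=(Kw,w)+(N_2(w),\Lambda Q).$$

**Lemma 2.4.**

1. *For $w\in H^1$ we have $\mathfrak q(w)\ge cD(w)-C\|P_dw\|_2^2$.*
2. *The mean in $s$ of $\mathcal F(e^{-is}\xi_0+e^{is}\zeta_0)$ equals $\pi$.*

*Proof.* (1) Let $X$ be the completion of $H^1$ for the norm $D^{1/2}$, and let $X_c=P_cX$. Since $\mathfrak q$ is bounded on $X$, it is enough to prove that it is coercive on $X_c$. On $P_cH^1$,
$$2\mathfrak q(w)=\langle\sigma_3(H-\Pi)\vec w,\vec w\rangle_{L^2}=\langle\sigma_3H(1-|H|^{-1})\vec w,\vec w\rangle_{L^2}\ge0.$$
So $\mathfrak q\ge0$ on $X_c$.

The form $\mathfrak q-D$ is compact on $X$. If coercivity fails, there is therefore $w\in X_c\setminus\{0\}$ with $\mathfrak q(w)=0$. The bilinear form $\mathfrak q(w,\cdot)$ then vanishes on $X_c$. It also vanishes on $N_g$, by (2.1) and (2.2). Hence $H\vec w=\Pi\vec w$.

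It follows that $\psi=(1+\Pi)\vec w$ solves $H\psi=\psi$, and $\nabla\psi\in L^2$ by Lemma 2.3. Lemma 2.2 gives $\psi=0$. Then also $(1-\Pi)\vec w=\sigma_1\bar\psi=0$. So $w=0$, a contradiction.

(2) By Lemma 2.2, $\Pi\psi_0$ is a multiple of $\psi_0$. Since $(\Pi-\sigma_3)\psi_0$ decays, $\Pi\psi_0=\psi_0$. For $w=e^{-is}\xi_0+e^{is}\zeta_0$ this gives $Kw=-2e^{is}\zeta_0$. So the mean of $\mathcal F(w)$ is
$$-2\|\zeta_0\|_2^2+I,\qquad I=2\int Q\Lambda Q\,(\xi_0^2+\xi_0\zeta_0+\zeta_0^2).$$
The equations for $\psi_0$ are
$$-\Delta\xi_0=Q^2(2\xi_0+\zeta_0),\qquad(2-\Delta)\zeta_0=Q^2(\xi_0+2\zeta_0).$$
Multiply them by $r\xi_0'$ and $r\zeta_0'$ respectively, add, and integrate over $\mathbb R^2$. The left sides give $-\pi\lim_{r\to\infty}(r\xi_0')^2-2\|\zeta_0\|_2^2$, and the right sides give $-I$. Thus $I=\pi+2\|\zeta_0\|_2^2$. ∎

**From now on $u$ is as in Theorem 1.1 and does not satisfy (1.2).** We work on $[t_0,T)$ with $t_0$ close to $T$.

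We apply the implicit function theorem to the decomposition in Theorem 2.1 (3). It gives $C^1$ parameters $\lambda,\gamma,b$ such that, with $y=x/\lambda$,
$$u=\lambda^{-1}e^{i\gamma-ib|y|^2/4}(Q+w),\qquad(w,|y|^2Q)=(w,i\Lambda Q)=(w,i\rho)=0. \tag{2.6}$$
Set $v=e^{-ib|y|^2/4}w$. Then $\lambda\approx\tilde\lambda$, the quantity $|b|+\|v\|_{H^1}$ is small, and
$$b^2+D(v)\lesssim\tilde b^2+D(\tilde v),\qquad\|\langle y\rangle^{-3}w\|_{H^1}^2\lesssim D(v). \tag{2.7}$$
Let $s=\int_{t_0}^t\lambda^{-2}$. Since $\lambda\lesssim T-t$, the variable $s$ ranges over $[0,\infty)$. Equation (1.1) becomes
$$iw_s=\mathcal Lw-N(w)+\mathcal M(Q+w),\qquad\mathcal M=ia_1\Lambda+a_2-\tfrac14a_3|y|^2, \tag{2.8}$$
where $a_1=\lambda_s/\lambda+b$, $a_2=\gamma_s-1$ and $a_3=b_s+b^2-2ba_1$. We set $|a|=\sum|a_j|$, $\delta=[w]_{1/2}$, and
$$A=2(w,Q)-(Kw,w).$$

**Lemma 2.5.** *We have $|a|\lesssim|A|+\delta^2$ and $|a_1|\lesssim\delta^2+|a|\delta$. Moreover*
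$$c_0a_3=A+\mathcal F(w)+O(\delta^3+|a|\delta), \tag{2.9}$$
$$A_s=\mathcal C(w)+O(\delta^4+|a|\delta^2), \tag{2.10}$$
*where $\mathcal C(w)=2(if(w),Q)-2(Kw,iN_2(w))$ is a bounded cubic form on $H^{1/2}_{-\kappa}$.*

*Proof.* Pair (2.8) with $\Lambda Q$, $i|y|^2Q$ and $\rho$, and use (2.1) and (2.6). The first pairing gives (2.9). The second gives the bound on $a_1$. The third gives $|a_2|\lesssim|a_3|+\delta^2+|a|\delta$. Together they give the bound on $|a|$.

The operator $i\mathcal M$ is antisymmetric and $i\mathcal MQ\in N_g$. So (2.8) and Lemma 2.3 yield
$$\tfrac d{ds}2(w,Q)=2(iN(w),Q)+2(w,i\mathcal MQ),$$
$$\tfrac d{ds}(Kw,w)=-2(w,iVw)+2(Kw,iN(w))+2(w,i\mathcal MQ)-2(Kw,i\mathcal Mw).$$
When we subtract, the terms with $\mathcal MQ$ cancel. The quadratic terms cancel too, because
$$(w,iVw)=\int Q^2\operatorname{Im}(w^2)=-(iN_2(w),Q).$$
Finally $|(Kw,if(w))|\lesssim\delta^4$ and $|(Kw,i\mathcal Mw)|\lesssim|a|\delta^2$, by Lemma 2.3 with $q=1/2$. ∎

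In the rest of the paper constants may depend on $u$.

**Lemma 2.6.** *For $t$ near $T$ we have $b^2+D(v)+|A|+|(w,Q)|+|a|\lesssim\lambda^2$.*

*Proof.* We first recall the argument of [R] that $\tilde p=\tilde b/\tilde\lambda$ is bounded. By (2.3),
$$\tilde\lambda\,\tilde p_t\ge\tfrac12\tilde p^2-C.$$
So $\tilde p$ is bounded from below. If $\tilde p>2\sqrt C$ at some time, then $\tilde p_t\ge\tilde p^2/(4\tilde\lambda)$ afterwards. Since $\int^Tdt/\tilde\lambda=\infty$, the function $\tilde p$ would become infinite before $T$. Hence $|\tilde b|\lesssim\tilde\lambda$.

Let $J=[t_1,t_1+c_1\lambda_1]$, with $\lambda_1=\lambda(t_1)$ and $c_1$ small. Integrating (2.3), a continuity argument gives $\tilde\lambda\approx\lambda_1$ on $J$ and $\int_JD(\tilde v)\,d\tilde s\lesssim\lambda_1$. Set $\Theta=(1+|E|)\lambda^2+b^2+D(v)$. The $s$-length of $J$ is comparable to $1/\lambda_1$, so by (2.7)
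$$\int_J\Theta\,ds\lesssim\lambda_1,\qquad\inf_J\Theta\lesssim\lambda_1^2.$$

Next we expand the energy. Using (2.6) and $\|v\|_4^4\lesssim\|v\|_2^2D(v)$, we get
$$2\lambda^2E=c_0b^2-2(w,Q)+\|\nabla v\|_2^2-(Vw,w)+O(\|v\|_{H^1}D(v)).$$
Replacing $w$ by $v$ in a localized quadratic form costs $O(|b|D(v))$. Therefore
$$A+2\lambda^2E=c_0b^2+\mathfrak q(v)+O\big((|b|+\|v\|_{H^1})D(v)\big).$$
This gives $|A|+|(w,Q)|\lesssim\Theta$, and then $\|P_dv\|_2\lesssim\Theta$. All constants in this paragraph are universal so far. For $\alpha^*$ small, Lemma 2.4 (1) therefore gives $\Theta\lesssim\lambda^2+|A|$.

By (2.10), $|A_s|\lesssim\Theta^{3/2}$. Hence
$$\sup_J\Theta\lesssim\lambda_1^2+\int_J\Theta^{3/2}ds\lesssim\lambda_1^2+\lambda_1\sup_J\Theta^{1/2}.$$
So $\Theta(t_1)\lesssim\lambda_1^2$. The bound on $|a|$ follows from Lemma 2.5. ∎

We increase $t_0$ so that Lemma 2.6 holds on $[t_0,T)$, and we set $p=b/\lambda$. Since $\lambda p_s=a_3+ba_1$, we have
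$$|p|\lesssim1,\qquad\lambda_t=-p+O(\lambda),\qquad c_0\lambda p_s=A+\mathcal F(w)+O(\lambda^2\delta). \tag{2.11}$$
From (2.7) and (2.8) we also get
$$[w]_1\lesssim\lambda,\qquad[iw_s-\mathcal Lw]_0+\|P_dw\|_{H^1}\lesssim\lambda^2. \tag{2.12}$$
For $s<0$ we set $w(s)=0$ and $\lambda(s)=\lambda|_{s=0}$. Since $(1/\lambda)_s=-\lambda_t$ is bounded,
$$|\lambda(s)^{-1}-\lambda(s')^{-1}|\lesssim|s-s'|,\qquad\lambda(s')\lesssim\langle s-s'\rangle\lambda(s),\qquad\lambda(s)\gtrsim\langle s\rangle^{-1}. \tag{2.13}$$
In particular, convolution in $s$ with a Schwartz function preserves bounds by powers of $\lambda$.

## §3 Estimates away from the thresholds

Fix a real even $\chi\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. For $0<\theta\le1/10$ let $j_\theta(s)$ have Fourier transform $\chi(\omega/\theta)$, and set $k_\theta(s)=2\cos(s)\,j_\theta(s)$. Convolution with $k_\theta$ selects the time frequencies near the thresholds $\pm1$. In this section constants may depend on $\theta$.

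**Lemma 3.1.** *Let $\mathcal U(s)=1_{s>0}\,e^{-isH}P_c$ and $\mathcal T=\mathcal U-k_\theta*\mathcal U$. For every $l$,*
$$\|\mathcal T(s)\|_{H^{1/2}_\kappa\to H^{1/2}_{-\kappa}}\lesssim_l\langle s\rangle^{-l}.$$

*Proof.* $\mathcal U(s)$ is uniformly bounded on $H^1$. By duality it is so on $H^{-1}$, and by interpolation on $H^{1/2}$. This settles $|s|\le1$.

The radial kernel of $(-\Delta-k^2-i0)^{-1}$ is $\frac{i\pi}2J_0(kr_<)H_0^{(1)}(kr_>)$. It follows that $R_0(\omega+i0):H^0_\kappa\to H^0_{-\kappa}$ is smooth for $\omega\ne\pm1$, and that its $l$-th derivative is $O(|\omega|^{-(l+1)/2})$ at infinity.

For real $\omega\notin\{0,\pm1\}$ the operator $1+\mathcal VR_0(\omega+i0)$ is invertible on $H^0_\kappa$, by Agmon's argument [A]. Indeed, let $F$ be in its kernel and $\psi=R_0(\omega+i0)F$. Since $\sigma_3\mathcal V$ is real symmetric, $\operatorname{Im}\langle\sigma_3F,\psi\rangle_{L^2}=0$. So the outgoing amplitude of $\psi$ vanishes and $\psi\in L^2$. Then $\psi=0$ by Lemma 2.2, and the Fredholm alternative applies.

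Near $\omega=0$ the operator $R(\omega)P_c$ is analytic. Thus the Fourier transform of $\mathcal T$, which is
$$-i(1-\hat k_\theta(\omega))R(\omega+i0)P_c,$$
is smooth on $\mathbb R$. By the resolvent identity and elliptic regularity, its $l$-th derivative has norm $O(\langle\omega\rangle^{1-(l+1)/2})$ from $H^0_\kappa$ to $H^2_{-\kappa}$. This is integrable for $l\ge4$, so $s^l\mathcal T(s)$ is bounded. ∎

Write $u=S+z$ with $S=\lambda^{-1}e^{i\gamma-ib|y|^2/4}Q$. By Lemma 2.6, $z$ is bounded in $H^1$. It solves $iz_t+\Delta z+f(z)=G$, where
$$G=-(2|S|^2z+S^2\bar z)-(2S|z|^2+\bar Sz^2)+\lambda^{-3}e^{i\gamma-ib|y|^2/4}\mathcal MQ. \tag{3.1}$$
By Lemma 2.6 again,
$$\|\langle x/\lambda\rangle^lG(t)\|_{L^1}\lesssim_l1\qquad\text{for all }l. \tag{3.2}$$
We define
$$z_{\rm lin}=e^{i(t-t_0)\Delta}z(t_0),\qquad\Phi=i\int_{t_0}^te^{i(t-t')\Delta}f(z(t'))\,dt',\qquad g_0(t)=\||x|^{-1}\nabla z_{\rm lin}(t)\|_2.$$

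**Lemma 3.2.** *$\nabla\Phi$ is bounded on $[t_0,T)\times\mathbb R^2$, and $g_0\in L^2(t_0,T)$. If $u_0\in H^2$, then $g_0$ is bounded.*

*Proof.* For radial $F$ and $t>0$,
$$|\partial_re^{it\Delta}F(r)|\le\frac1{2t}\int_0^\infty\Big|J_1\Big(\frac{rr'}{2t}\Big)\Big|\,|F'(r')|\,r'dr'.$$
We have $|J_1(\beta)|\lesssim\min(\beta,\beta^{-1/2})$, which is integrable for $d\beta/\beta$. Splitting $r'$ into dyadic ranges and integrating in time, we get
$$|\nabla\Phi|\lesssim\sum_{R\in2^{\mathbb Z}}\sup_t\|\nabla f(z)\|_{L^1(R\le|x|\le2R)}\lesssim\sum_{R\in2^{\mathbb Z}}\sup_t\|z\|_{L^4(R\le|x|\le2R)}^2.$$
For $R\le1$ the last summand is $\lesssim R^{1/2}\sup_t\|z\|_8^2$. For $R\ge1$ it is $\lesssim R^{-1/2}$, because $|z|\lesssim|x|^{-1/2}$ by the radial Sobolev inequality. So the sum converges.

The function $r^{-1}\partial_rz_{\rm lin}$ is a radial $L^2$ solution of the free Schrödinger equation on $\mathbb R^4$. So $g_0\in L^2$ follows from the estimate $\||x|^{-1}e^{it\Delta}F\|_{L^2(\mathbb R\times\mathbb R^4)}\lesssim\|F\|_2$ of [KY].

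If $u_0\in H^2$, then $z(t_0)\in H^2$ and $g_0\le\|\nabla^2z(t_0)\|_2$. ∎

Set $w_\theta=k_\theta*w$, with convolution in $s$, and $h=[w-w_\theta]_{1/2}$.

**Lemma 3.3.** *There is $g\in L^2((t_0,T),dt)$, with $g\ge1$, such that $h\lesssim\lambda^2g$ for $t$ near $T$. If $u_0\in H^2$ we can take $g=1$.*

*Proof.* Fix $t_1$ near $T$. Let $s_1,\lambda_1,\gamma_1$ be the values of $s,\lambda,\gamma$ at $t_1$, and set $L=\lambda_1^{-1/10}$. We call a term negligible if it is $O(\lambda_1^l)$ for every $l$.

*Step 1. Frozen coordinates.* For $\tau=(t-t_1)/\lambda_1^2\in[-L,L]$ define $Z$ by
$$z(t,x)=\lambda_1^{-1}e^{i(\gamma_1+\tau)}Z(\tau,x/\lambda_1). \tag{3.3}$$
By (2.11) and Lemma 2.6,
$$|b|+\Big|\frac\lambda{\lambda_1}-1\Big|+\Big|\frac{ds}{d\tau}-1\Big|+|s-s_1-\tau|+|\gamma-\gamma_1-\tau|\lesssim\lambda_1\langle\tau\rangle^2. \tag{3.4}$$
Also $D(Z)\lesssim\lambda_1^2$, and $\|f(Z)\|_2=\lambda_1^2\|f(z)\|_2\lesssim\lambda_1^2$. From (3.4) we get
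$$[w(s)-Z(\tau)]_0\lesssim\lambda_1^2\langle\tau\rangle^2,\qquad[w(s_1)-Z(0)]_1\lesssim\lambda_1^2. \tag{3.5}$$
In the coordinates (3.3), $S$ equals $Q$ up to a term which is $O(\lambda_1\langle\tau\rangle^2e^{-|y|/2})$ together with its gradient. Since $H^1\cdot H^1\subset H^{1/2}$, (3.1) gives
$$iZ_\tau=\mathcal LZ-f(Z)+F,\qquad\|F(\tau)\|_{H^{1/2}_\kappa}\lesssim\lambda_1^2\langle\tau\rangle^2. \tag{3.6}$$

Let $Y$ solve
$$iY_\tau=(-\Delta+1)Y-f(Z),\qquad Y(-L)=Z(-L).$$
The difference $Z-Y$ solves the free equation with source $F-VZ$, which is $O(\lambda_1)$ in $H^{1/2}$. Hence $\|Y\|_{H^{1/2}}\lesssim1$. We extend $Z,Y,F$ by zero outside $[-L,L]$.

*Step 2. The free part.* We claim that for $k\in\{k_\theta,k_{\theta/2}\}$ and $|\tau|\le L/4$,
$$[(Y-k*Y)(\tau)]_{1/2}\lesssim\lambda_1^2\Big(1+g_0(\tau)+\int_{-L}^L\langle\tau-\tau'\rangle^{-10}g_0(\tau')\,d\tau'\Big). \tag{3.7}$$
Put $\tilde Y=e^{i\tau}Y$. The function $k(\tau)e^{i\tau}$ has integral 1, and all its higher moments vanish. Up to a negligible term, the left side of (3.7) is the norm of
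$$\int_{|\tau'|\le L/4}k(\tau')e^{i\tau'}\big(\tilde Y(\tau)-\tilde Y(\tau-\tau')\big)\,d\tau'. \tag{3.8}$$
By Duhamel's formula $\tilde Y=Y_1+Y_2$, where $Y_j(\tau,y)=\lambda_1e^{-i\gamma_1}z_j(t,\lambda_1y)$ and
$$z_1=z_{\rm lin}+\Phi,\qquad z_2(t)=-i\int_{t_0}^{t_1-L\lambda_1^2}e^{i(t-t')\Delta}G(t')\,dt'.$$

Lemma 3.2 and scaling give $[\nabla Y_1]_0\lesssim\lambda_1^2(1+g_0)$. Let $\beta(\tau)=\int\varphi Y_1$ for a fixed $\varphi\in C_c^\infty$ of integral 1. The weighted Poincaré inequality and the equation $i\partial_\tau Y_1=-\Delta Y_1-e^{i\tau}f(Z)$ give
$$[Y_1-\beta]_1+|\beta'|\lesssim\lambda_1^2(1+g_0).$$
So the contribution of $Y_1$ to (3.8) satisfies (3.7).

For $Y_2$ take $|\tau|\le L/2$. In the integral defining $z_2$ we have $t-t'\ge L\lambda_1^2/2$. Since $\lambda_t$ is bounded, this implies $\lambda(t')\lesssim(t-t')^{1/2}$. We differentiate the free kernel and use (3.2). For $l\ge1$ this gives
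$$|\partial_t^lz_2|+\lambda_1|\nabla\partial_t^lz_2|\lesssim\langle x/\lambda_1\rangle^{2l+1}\int_{t_0}^{t_1-L\lambda_1^2}\frac{dt'}{(t-t')^{1+l}}.$$
Hence $[\partial_\tau^lY_2]_1\lesssim_l\lambda_1L^{-l}$. By Taylor's formula and the vanishing moments, the contribution of $Y_2$ to (3.8) is negligible. This proves (3.7).

*Step 3. The scattered part.* The difference $U=Z-Y$ solves $iU_\tau=\mathcal LU-VY+F$ with $U(-L)=0$. So
$$P_cU=\mathcal U*(iVY-iF)\qquad\text{for }\tau\le L,$$
and the right side is $O(L)$ in $H^{1/2}$ for all $\tau$. Since $\hat k_\theta=1$ on the support of $\hat k_{\theta/2}$, we have $\mathcal T*k_{\theta/2}=0$. Thus at $\tau=0$, up to a negligible term,
$$P_c(U-k_\theta*U)=\mathcal T*\big(iV(Y-k_{\theta/2}*Y)-iF\big).$$
We estimate this by Lemma 3.1, (3.6) and (3.7). The range $|\tau|>L/4$ is negligible. By (2.12) and (3.5), $\|P_dZ(\tau)\|_{H^1}\lesssim\lambda_1^2\langle\tau\rangle^2$. Altogether
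$$[(Z-k_\theta*Z)(0)]_{1/2}\lesssim\lambda_1^2g(s_1),\qquad g(s)=1+g_0(s)+\int_0^\infty\langle s-s'\rangle^{-10}g_0(s')\,ds'.$$
By (2.13) and Young's inequality, $\lambda g\in L^2(ds)$, that is $g\in L^2(dt)$. If $u_0\in H^2$, then $g$ is bounded and can be replaced by 1.

*Step 4. Return to $w$.* Set
$$W=(k_\theta*w)(s_1)-(k_\theta*Z)(0),\qquad W_1=(k_\theta'*w)(s_1)-(k_\theta'*Z)(0).$$
By (3.4) and (3.5), $[W]_0+[W_1]_0\lesssim\lambda_1^2$. By (2.12) and (3.6), $[\mathcal LW-iW_1]_0\lesssim\lambda_1^2$. Here the boundary terms at $s=0$ and $\tau=\pm L$ are negligible, the first one by (2.13). Elliptic regularity gives $[W]_1\lesssim\lambda_1^2$. With Step 3 and the second bound in (3.5), this proves the lemma. ∎

## §4 The reduced system and proof of Theorem 1.1

Set $\lambda^*(t)=\sup_{t\le t'<T}\lambda(t')$. Since $z$ is bounded in $H^1$ and $|b|\lesssim\lambda$,
$$\|\nabla u\|_2=\|\nabla Q\|_2/\lambda+O(1),\qquad\Omega\approx\lambda^*/\lambda. \tag{4.1}$$
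The theorem follows from the next proposition, which is proved in §5.

**Proposition 4.1.** *After increasing $t_0$, there are functions $m\ge0$ and $g\ge1$ on $[t_0,T)$, with $g\in L^2(t_0,T)$, such that*
$$|p|\lesssim1,\qquad|\lambda_t+p|\lesssim\lambda,\qquad m\lesssim1/\lambda. \tag{4.2}$$
*Moreover, with $\mathcal A(t)=\int_t^T\lambda^3g\,m\,dt'$, for all $t_0\le t_1<t_2<T$,*
$$p(t_2)-p(t_1)\ge c\int_{t_1}^{t_2}m\,dt-C\int_{t_1}^{t_2}\frac{\mathcal A}{\lambda^3}\,dt-C\lambda^*(t_1). \tag{4.3}$$
*If $u_0\in H^2$, then $g=1$.*

If $p\to\ell>0$, then $\lambda/(T-t)\to\ell$ by (4.2), and (1.3) holds by (4.1).

For large $j$ let $T_j$ be the last time at which $\lambda=2^{-j}$. Set $I_j=[T_j,T_{j+1}]$ and $m_j=\int_{I_j}m\,dt$. On $I_j$ we have $2^{-j-1}\le\lambda^*\le2^{-j}$. By (4.2),
$$\mathcal A(T_j)\lesssim4^{-j}\int_{T_j}^Tg\,dt. \tag{4.4}$$

**Proof of Theorem 1.1 (1).** Assume $u_0\in H^2$ and $\Omega^3\in L^1$. We must prove (1.3).

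Set $e_j=8^j\mathcal A(T_j)$. Then $e_j\le m_j+e_{j+1}/8$. By (4.3) on $I_j$, for large $j$,
$$m_j\le C+Ce_j\int_{I_j}\Omega^3dt\le C+\tfrac12e_j.$$
So $e_j\le2C+e_{j+1}/4$. Since $e_j\lesssim2^j$ by (4.4), iteration shows that $e_j$ is bounded.

Therefore $\mathcal A/\lambda^3\lesssim\Omega^3$ is integrable. Since $p$ is bounded, (4.3) shows that $m\in L^1$ and that $p$ has a limit $\ell$ at $T$.

Suppose $\ell\le0$, and let $t_2\to T$ in (4.3). Using $\mathcal A(t)\le\lambda^*(t)^3\int_t^Tm$, we obtain
$$p(t)+c\int_t^Tm\le C\Big(\int_t^T\Omega^3\Big)\int_t^Tm+C\lambda^*(t).$$
For $t$ near $T$ this gives $p\le C\lambda^*$, hence $-\lambda_t\le C\lambda^*$. Integrating up to $T$, where $\lambda$ vanishes, we find
$$\lambda^*(t)\le C(T-t)\lambda^*(t).$$
This is impossible for $t$ near $T$. So $\ell>0$. ∎

**Proof of Theorem 1.1 (2).** Now $\Omega$ is bounded, so $\lambda\approx2^{-j}$ on $I_j$. Set
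$$\alpha_j^2=4^j\mathcal A(T_j),\qquad G_j=\|g\|_{L^2(T_j,T)},\qquad p_j=2^{-j}+\sup_{[T_j,T)}\max(p,0),\qquad\tau_j=T-T_j.$$
Then $G_j\to0$, and $\alpha_j\to0$ by (4.4).

Since $\lambda_t(T_j)\le0$, we have $p(T_j)\ge-C2^{-j}$. So (4.3) on $I_j$ gives
$$m_j\lesssim p_j+2^j\alpha_j^2|I_j|.$$
By (4.2), $m\lesssim\lambda^{-1/2}m^{1/2}$. The Cauchy–Schwarz inequality then gives
$$\alpha_j^2-\tfrac14\alpha_{j+1}^2=4^j\int_{I_j}\lambda^3gm\,dt\lesssim2^{-j/2}G_jm_j^{1/2}\lesssim G_j(2^{-j}p_j)^{1/2}+G_j\alpha_j|I_j|^{1/2}.$$
We bound the last term, with its constant, by $\frac12\alpha_j^2+CG_j^2|I_j|$, and we sum. As $G_j$ and $p_j$ are nonincreasing,
$$\Sigma_j:=\sum_{i\ge j}\alpha_i^2\lesssim G_j(2^{-j}p_j)^{1/2}+G_j^2\tau_j. \tag{4.5}$$
In particular $\Sigma_j\to0$.

We claim that there is $C_1$ such that, for all large $M$ and all $t\ge T_j$,
$$p(t)\ge M(\Sigma_j^{1/2}+2^{-j})\quad\Longrightarrow\quad p\ge(1-C_1/M)\,p(t)\ \text{ on }[t,T). \tag{4.6}$$
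Let $q=p(t)$. As long as $p\ge q/2$ we have $-\lambda_t\ge q/4$, so the time spent in each $I_i$ is at most $4\cdot2^{-i}/q$. On $I_i$ we have $\mathcal A/\lambda^3\lesssim2^i\alpha_i^2$. Thus (4.3) gives
$$p\ge q-C\Sigma_j/q-C2^{-j}\ge(1-C_1/M)q,$$
and (4.6) follows by continuity.

If $\ell=\limsup_{t\to T}p>0$, we can apply (4.6) with $M$ arbitrarily large. Then $p\to\ell$ and (1.3) holds.

Otherwise (4.6) implies $p_j\lesssim\Sigma_j^{1/2}+2^{-j}$. Integrating $\lambda_t$ over $[T_j,T)$ and using (4.2) gives $2^{-j}\lesssim p_j\tau_j$. With (4.5) we get
$$p_j^2\lesssim G_j\tau_j^{1/2}p_j+G_j^2\tau_j+\tau_j^2p_j^2.$$
So $p_j\lesssim G_j\tau_j^{1/2}$ and $2^{-j}\lesssim G_j\tau_j^{3/2}$. For $t\in I_{j-1}$ this gives $\lambda(t)\lesssim G_j(T-t)^{3/2}$. Since $G_j\to0$, the third alternative holds. ∎

**Proof of Corollary 1.2.** The pseudo-conformal transform
$$\tilde u(\tau,x)=|\tau|^{-1}e^{i|x|^2/(4\tau)}u(-1/\tau,x/|\tau|),\qquad-1\le\tau<0,$$
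is a radial $H^1$ solution with the same mass as $u$. By the virial identity $\|xu(t)\|_2\lesssim t$ for $t\ge1$. So for $t=-1/\tau$,
$$\|\nabla\tilde u(\tau)\|_2=t\,\big(\|\nabla u(t)\|_2+O(1)\big).$$
Thus $\tilde u$ blows up at $\tau=0$, has a rate, and satisfies neither (1.2) nor (1.3). Claim 2 of Theorem 1.1 gives the first statement.

If $u_0\in H^2$ and $|x|^2u_0\in L^2$, these properties persist, so $\tilde u(-1)\in H^2$. This contradicts claim 1. ∎

## §5 Proof of Proposition 4.1

Let $\phi={}^t(\xi,\zeta)=j_\theta*(e^{is}\vec w)$ and $n=[\phi]_1$. Then
$$w_\theta=e^{-is}\xi+e^{is}\bar\zeta,\qquad\delta\lesssim n+h,\qquad n+h\le C_\theta\lambda.$$
In this section $I=[s_1,s_2]$ corresponds to $[t_1,t_2]$, and $\lambda^*=\lambda^*(t_1)$.

For any rapidly decreasing $k\ge0$ we have
$$\int_I\frac{k*n^2}\lambda\,ds\le(\|k\|_{L^1}+C_k\lambda^*)\int_I\frac{n^2}\lambda\,ds+C_{k,\theta}\lambda^*. \tag{5.1}$$
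To see this, consider $\int_Ik(s-s')\lambda(s)^{-1}ds$ and use (2.13). For $s'\in I$ it is at most $\|k\|_{L^1}\lambda(s')^{-1}+C_k$. For $s'\notin I$ it is at most $C_k\lambda(s')^{-1}\langle\operatorname{dist}(s',I)\rangle^{-10}$, while $n(s')^2/\lambda(s')\le C_\theta\lambda^*\langle\operatorname{dist}(s',I)\rangle$.

**Lemma 5.1.** *If $\theta$ is small and then $s_1$ is large,*
$$\int_I\frac{\mathcal F(w_\theta)}\lambda\,ds\ge c\int_I\frac{n^2}\lambda\,ds-C\lambda^*.$$

*Proof.* Constants without a subscript are independent of $\theta$ in this proof. Write
$$\mathcal F(w_\theta)=\mathcal F_0(\phi)+\operatorname{Re}\big(e^{-2is}\mathcal F_1(\phi)\big),$$
with $\mathcal F_0$ Hermitian and $\mathcal F_1$ complex quadratic. Both are bounded on $H^1_{-\kappa}$, and $\mathcal F_0(\psi_0)=\pi$ by Lemma 2.4 (2).

By (2.12),
$$[(H-1)\phi-i\phi_s]_{-1}\le C_\theta\lambda^2.$$
The jump of $w$ at $s=0$ is included in this bound, by (2.13). By (2.4), $\phi$ is within distance $C[\phi_s]_1+C_\theta\lambda^2$ of the line spanned by $\psi_0$. Therefore
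$$\mathcal F_0(\phi)\ge cn^2-C[\phi_s]_1^2-C_\theta\lambda^4.$$

In the oscillating term we integrate by parts. Since $(1/\lambda)_s$ is bounded,
$$\Big|\int_I\frac{e^{-2is}\mathcal F_1(\phi)}\lambda\,ds\Big|\le C\int_I\frac{n[\phi_s]_1+\lambda n^2}\lambda\,ds+C_\theta\lambda^*.$$

The time frequencies of $\phi$ lie in $[-2\theta,2\theta]$. So $\phi_s=j_{2\theta}'*\phi$, where $\|j_{2\theta}'\|_{L^1}=C\theta$. By the Cauchy–Schwarz inequality, $[\phi_s]_1^2\le k*n^2$ with $k$ rapidly decreasing and $\|k\|_{L^1}\le C\theta^2$.

We now apply (5.1), taking first $\theta$ small and then $s_1$ large. The terms with $\phi_s$ and the term $\lambda n^2$ are absorbed. The remaining error satisfies $\int_I\lambda^3ds=\int_{t_1}^{t_2}\lambda\,dt\lesssim\lambda^*$. ∎

We fix this $\theta$, take $g$ from Lemma 3.3, and define
$$m=(n^2+h^2)/\lambda^3.$$
Then (4.2) follows from (2.11) and $n+h\lesssim\lambda$. Note that $m\,dt=\lambda^{-1}(n^2+h^2)\,ds$.

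**Lemma 5.2.** *There is a rapidly decreasing $k\ge0$ such that, for $t$ near $T$,*
$$|A|\lesssim\mathcal A+\lambda\,(k*n^2).$$

*Proof.* The bounded function $\mathcal C(w_\theta(s))$ has time frequencies within $6\theta$ of $\{\pm1,\pm3\}$. This is a compact set which does not contain 0. Hence $\mathcal C(w_\theta)=B_s$, where $B=\tilde k*\mathcal C(w_\theta)$ for a Schwartz function $\tilde k$. By (2.13),
$$|B|\lesssim|\tilde k|*n^3\lesssim\lambda\,(k*n^2),\qquad k(s)=\langle s\rangle|\tilde k(s)|.$$
By (2.10), Lemma 2.6 and Lemma 3.3,
$$|(A-B)_s|\lesssim|\mathcal C(w)-\mathcal C(w_\theta)|+\lambda^2\delta^2\lesssim(n^2+h^2)(h+\lambda^2)\lesssim\lambda^2g\,(n^2+h^2).$$
Both $A$ and $B$ tend to 0 as $s\to\infty$. Integrating from $+\infty$ gives
$$|A-B|\lesssim\int_t^T\lambda^3gm\,dt'=\mathcal A.\qquad∎$$

To conclude, we divide the last identity of (2.11) by $\lambda$ and integrate over $I$. Since $|\mathcal F(w)-\mathcal F(w_\theta)|\lesssim nh+h^2$, we get
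$$c_0\big(p(t_2)-p(t_1)\big)\ge\int_I\frac{\mathcal F(w_\theta)-|A|-C\big(nh+h^2+\lambda^2(n+h)\big)}\lambda\,ds.$$
By Lemma 5.2 and (5.1),
$$\int_I\frac{|A|}\lambda\,ds\lesssim\int_{t_1}^{t_2}\frac{\mathcal A}{\lambda^3}\,dt+\lambda^*\int_I\frac{n^2}\lambda\,ds+\lambda^*.$$
For $s_1$ large, Lemma 5.1 and Young's inequality therefore give
$$p(t_2)-p(t_1)\ge c\int_I\frac{n^2+h^2}\lambda\,ds-C\int_I\frac{h^2+\lambda^4}\lambda\,ds-C\int_{t_1}^{t_2}\frac{\mathcal A}{\lambda^3}\,dt-C\lambda^*.$$
The first integral equals $\int_{t_1}^{t_2}m\,dt$. By Lemma 3.3 the second is at most $C\int_{t_1}^{t_2}\lambda g^2dt\le C\lambda^*$. This is (4.3), and Proposition 4.1 is proved. ∎

## References

[A] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Sc. Norm. Super. Pisa 2 (1975), 151–218.

[BW] J. Bourgain, W. Wang, *Construction of blowup solutions for the nonlinear Schrödinger equation with critical nonlinearity*, Ann. Sc. Norm. Super. Pisa 25 (1997), 197–215.

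[BP] V. S. Buslaev, G. S. Perelman, *On the stability of solitary waves for nonlinear Schrödinger equations*, Amer. Math. Soc. Transl. Ser. 2, 164 (1995), 75–98.

[C] S. Cuccagna, *An invariant set in energy space for supercritical NLS in 1D*, J. Math. Anal. Appl. 352 (2009), 634–644.

[FMR] G. Fibich, F. Merle, P. Raphaël, *Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schrödinger equation*, Physica D 220 (2006), 1–13.

[FP] G. Fibich, G. Papanicolaou, *Self-focusing in the perturbed and unperturbed nonlinear Schrödinger equation in critical dimension*, SIAM J. Appl. Math. 60 (1999), 183–240.

[KY] T. Kato, K. Yajima, *Some examples of smooth operators and the associated smoothing effect*, Rev. Math. Phys. 1 (1989), 481–496.

[KS] J. Krieger, W. Schlag, *Non-generic blow-up solutions for the critical focusing NLS in 1-D*, J. Eur. Math. Soc. 11 (2009), 1–125.

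[KK] B. Kwak, S. Kwon, *A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schrödinger equation*, arXiv:2602.21968.

[MMR1] Y. Martel, F. Merle, P. Raphaël, *Blow up for the critical generalized Korteweg–de Vries equation. I: Dynamics near the soliton*, Acta Math. 212 (2014), 59–140.

[MMR2] Y. Martel, F. Merle, P. Raphaël, *Blow up for the critical gKdV equation III: exotic regimes*, arXiv:1209.2510.

[MP] Y. Martel, D. Pilod, *Finite point blowup for the critical generalized Korteweg–de Vries equation*, arXiv:2107.00268.

[MaR] Y. Martel, P. Raphaël, *Strongly interacting blow up bubbles for the mass critical nonlinear Schrödinger equation*, Ann. Sci. Éc. Norm. Supér. 51 (2018), 701–737.

[M] F. Merle, *Determination of blow-up solutions with minimal mass for nonlinear Schrödinger equations with critical power*, Duke Math. J. 69 (1993), 427–454.

[MR1] F. Merle, P. Raphaël, *Sharp upper bound on the blow-up rate for the critical nonlinear Schrödinger equation*, Geom. Funct. Anal. 13 (2003), 591–642.

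[MR2] F. Merle, P. Raphaël, *On universality of blow-up profile for $L^2$ critical nonlinear Schrödinger equation*, Invent. Math. 156 (2004), 565–672.

[MR3] F. Merle, P. Raphaël, *The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schrödinger equation*, Ann. of Math. 161 (2005), 157–222.

[MR4] F. Merle, P. Raphaël, *On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schrödinger equation*, J. Amer. Math. Soc. 19 (2006), 37–90.

[MRS] F. Merle, P. Raphaël, J. Szeftel, *The instability of Bourgain–Wang solutions for the $L^2$ critical NLS*, Amer. J. Math. 135 (2013), 967–1017.

[P] G. Perelman, *On the formation of singularities in solutions of the critical nonlinear Schrödinger equation*, Ann. Henri Poincaré 2 (2001), 605–673.

[R] P. Raphaël, *Stability of the log-log bound for blow up solutions to the critical non linear Schrödinger equation*, Math. Ann. 331 (2005), 577–609.

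[W] M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985), 472–491.
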